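\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[A gap theorem for Ricci-flat manifolds]{A gap theorem for Ricci-flat manifolds that split at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete Ricci-flat manifold with tangent cone $\R\times\R^{n-1}/\Gamma$ at infinity, where the second factor has an isolated singularity, carries a nonconstant harmonic function $u$ of linear growth. Either $u$ splits the manifold, or $\int_{B_r}|\nabla^2u|^2=r^{1+o(1)}$. In dimension five this covers every singular tangent cone that splits off a line.
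\end{abstract}
\maketitle

\section{Introduction}

Cheeger and Colding \cite{CC} showed that the tangent cones at infinity of a complete Ricci-flat manifold with Euclidean volume growth are metric cones. A cone with smooth cross-section is unique and is approached at a definite rate, by work of Cheeger-Tian \cite{CT} and Colding-Minicozzi \cite{CM}. Outside K\"ahler geometry (see \cite{DS}), much less is known about cones that split off a line. Such a splitting need not come from a splitting of the manifold, as the Calabi-Yau metrics of \cite{CR,Li,Sze} show. Huang and Ozuch \cite{HO} recently proved that in dimension five a tangent cone that splits is unique, and asked whether there are Ricci-flat five-manifolds that split only at infinity. Their theorem gives no rate. This leaves two problems open: how fast does the manifold approach its cone, and what rate forces it to be a product? We determine both exponents for cylinders over flat cones with an isolated singularity, in every dimension. The two exponents coincide.\\

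We measure the distance to the cone with functions that play the roles of the linear coordinate and the squared radius. Let $(M^n,g)$ be complete and Ricci-flat, fix $p\in M$, and write $B_r=B_r(p)$. A \emph{pair} on $B_r$ consists of functions $u,v$ with
\[
\Delta u=0,\qquad \Delta v=2n .
\]
It is \emph{normalized} on $B_r$ if $u$ and the three functions
\begin{equation}\label{eq_phi}
\varphi_0=|\nabla u|^2-1,\qquad \varphi_1=\langle\nabla u,\nabla v\rangle-2u,\qquad \varphi_2=|\nabla v|^2-4v
\end{equation}
have mean zero on $B_r$. Its \emph{energy} is the scale invariant quantity
\[
\fint_{B_r}\left(r^2|\nabla^2u|^2+|\nabla^2v-2g|^2\right).
\]
Let $N(r)$ be the infimum of the energies of normalized pairs on $B_r$, or $1$ if this infimum exceeds $1$. Our main result is the following dichotomy.

\begin{theorem}\label{thm_main}
Let $(M^n,g)$, $n\geq5$, be a complete Ricci-flat manifold with Euclidean volume growth. Suppose that one of its tangent cones at infinity is $\cC=\R\times\R^{n-1}/\Gamma$, where $\Gamma\subset O(n-1)$ is finite, nontrivial, and acts freely on the unit sphere. Then $\cC$ is the only tangent cone at infinity, $N(r)\leq r^{3-n+o(1)}$, and $M$ carries a nonconstant harmonic function $u$ with bounded gradient. Moreover, exactly one of the following holds:
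\begin{enumerate}
\item[(a)] $\nabla^2u\equiv0$, and $M$ splits isometrically as $\R\times X$.
\item[(b)] As $r\to\infty$,
\[
N(r)=r^{3-n+o(1)}\qquad\text{and}\qquad\int_{B_r}|\nabla^2u|^2=r^{1+o(1)}.
\]
\end{enumerate}
\end{theorem}

Nothing is assumed about the ALE spaces that may bubble off along the singular line. They may be unstable or nonintegrable, and they may form trees. The proof also gives $|\Rm|\leq r^{-(n+1)/2+o(1)}$ in any region that stays away from the singular line in the blowdown. For $n=5$, the uniqueness of the cone and the bound $|\Rm|=o(r^{-2})$ in such regions are due to \cite{HO}. In that dimension the hypothesis on the shape of the cone can be dropped.

\begin{cor}\label{cor_five}
Let $M^5$ be complete and Ricci-flat with Euclidean volume growth. A tangent cone at infinity splits off a line if and only if $M$ carries a nonconstant harmonic function of linear growth. Every such function $u$ satisfies either $\nabla^2u\equiv0$ or $\int_{B_r}|\nabla^2u|^2=r^{1+o(1)}$.
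\end{cor}

For the proof we blow down at scales where a weighted version of $N$ is largest, and divide by $N$. These scales are P\'olya peaks (see \cite{DSh}), and the use of a normalized limit near a cylindrical cone follows Simon \cite{Sim}. Here, however, the limit is not a Jacobi field, because all of the energy concentrates on the singular line. It leaves behind a function $\beta\geq0$ on the line, which one can think of as the volume missing from the transversal slices. For a single ALE space, the link between missing volume and the trace-free Hessian of a solution of $\Delta v=2n$ was found by Biquard-Hein \cite{BH}. Ozuch \cite{Ozu} used their result to obstruct desingularizations. Our main new tool is an integral identity, Lemma \ref{lem_identity}, which needs no gauge and no description of the bubbles. It gives a second order equation for $\beta$ with one constant of integration. If the constant vanishes, then $\beta^{1/(n-1)}$ is convex, and we show that this violates Brendle's isoperimetric inequality \cite{Bre}. A nonzero constant fixes the exponent.\\

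The exponent in (b) is the one to expect, for $n=5$, if the slices are hyperk\"ahler ALE spaces whose periods move along an affine line, since the missing volume is quadratic in the periods \cite{BH}. We do not construct such manifolds. Thus we do not answer the existence question of \cite{HO}, but we find the rate that every example must have. We also do not remove the $o(1)$ from the exponents.

\section{Notation and preliminaries}

Let $M$ be as in Theorem \ref{thm_main} and put $m=n-1\geq4$. We write points of $\cC$ as $(y,x)$, set $s=|x|^2$, and call $\{s=0\}$ the axis. Tensors on $\cC$ are identified with $\Gamma$-invariant tensors on $\R^n$. Given $r_i\to\infty$, we write $M_i=(M,r_i^{-2}g,p)$. Balls and pairs on $M_i$ refer to the rescaled metric. We pass to subsequences without relabeling.

We use the gradient estimate, the mean value inequality for subharmonic functions, and the scale invariant Sobolev-Poincar\'e inequalities on balls (see \cite{HK}), all of which hold when $\Ric\geq0$. We also need the following facts.
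\begin{itemize}
\item[(F1)] If $M_i\to\cC$, then the volume measures converge, and the convergence is smooth away from the axis \cite{And,CC2,Col}. In particular, $M$ has asymptotic volume ratio $1/|\Gamma|$.
\item[(F2)] If $M_i\to\cC$, then $N(r_i)\to0$. If $N(r_i)\to0$, then every limit of the $M_i$ splits off a line \cite{CC}.
\item[(F3)] Every smooth bounded domain $\Omega\subset M$ satisfies $|\partial\Omega|\geq n(\omega_n/|\Gamma|)^{1/n}|\Omega|^{1-1/n}$, where $\omega_n$ is the volume of the Euclidean unit ball \cite{Bre}.
\item[(F4)] Let $d\geq3$, and let $\gamma_i$ converge smoothly to the round metric on $S^d/\Gamma$, with $\Ric(\gamma_i)-(d-1)\gamma_i=O(\delta_i)$ in $C^1$. Then, up to diffeomorphism, $\gamma_i$ is $O(\delta_i)$-close in $C^2$ to the round metric.
\end{itemize}
Fact (F4) is the inverse function theorem in Bianchi gauge. Twice the linearized operator is $\nabla^*\nabla+2$ on trace-free tensors and $\nabla^*\nabla-2(d-1)$ on pure trace tensors, and both are invertible.\\

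For a pair $(u,v)$ we write
\[
S=\nabla^2u,\qquad T=\nabla^2v-2g,\qquad w=v-u^2,\qquad \varphi=(\varphi_0,\varphi_1,\varphi_2).
\]
Since $M$ is Ricci-flat, the trace-free tensors $S$ and $T$ lie in the kernel of the Lichnerowicz Laplacian. Differentiating \eqref{eq_phi} and using the Bochner formula gives
\begin{align}
\nabla\varphi_0&=2S\nabla u,&\nabla\varphi_1&=S\nabla v+T\nabla u,&\nabla\varphi_2&=2T\nabla v,\label{eq_grad}\\
\Delta\varphi_0&=2|S|^2,&\Delta\varphi_1&=2\langle S,T\rangle,&\Delta\varphi_2&=2|T|^2.\label{eq_bochner}
\end{align}
A pair with nonconstant $u$ can be normalized on any smaller ball by replacing it with $(k_1u+k_2,\,v+k_3u+k_4)$, where $k_1>0$. This replaces $(S,T)$ with $(k_1S,T+k_3S)$.

\begin{lemma}\label{lem_compact}
Suppose $M_i\to\cC$, and let $(u_i,v_i)$ be normalized pairs on $B_L\subset M_i$ whose energies tend to zero.
\begin{enumerate}
\item[(i)] If $h_i$ has constant Laplacian on $B_L$, if $\int|\nabla^2h_i|^2$ is bounded, and if $\int\langle\nabla h_i,\nabla u_i\rangle=0$, then $\int|\nabla h_i|^2$ is bounded.
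\item[(ii)] After adjusting the sign of $u_i$, we have $(u_i,v_i)\to(y,y^2+s)$ locally uniformly, with locally bounded gradients, and smoothly away from the axis. The constants that normalize the pair on $B_t$ tend to $(1,0,0,0)$, locally uniformly for $t\in(0,L]$.
\item[(iii)] Let $(u_i',v_i')$ be normalized pairs on $B_{L_i}$, where $L_i\geq L$ is bounded. Suppose both pairs have energy $O(\delta_i^2)$, where $\delta_i\to0$, and choose signs as in \textup{(ii)}. Then on $B_L$
\[
u_i'-u_i=\delta_ih_i,\qquad v_i'-v_i=\kappa_iu_i+\delta_i\tilde h_i,
\]
where $\kappa_i\to0$, and $h_i,\tilde h_i$ are harmonic with bounded Dirichlet integrals.
\item[(iv)] Locally uniformly bounded harmonic functions $h_i$ on $B_L$ subconverge to a smooth harmonic function $h$, and $|\nabla^2h_i|^2dV\rightharpoonup|\nabla^2h|^2dV$. Conversely, every smooth harmonic function on $B_L\subset\cC$ is such a limit on $B_{L/2}$.
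\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, we can rescale $h_i$ so that $\fint|\nabla h_i|^2=1$ and $\int|\nabla^2h_i|^2\to0$. By the Poincar\'e inequality, $|\nabla h_i|\to1$ in $L^2(B_L)$. Away from the axis, $\nabla h_i$ converges smoothly to a parallel unit field. This field is $\pm\partial_y$, because $\Gamma$ fixes no nonzero vector. The same applies to $\nabla u_i$. Hence $\fint\langle\nabla h_i,\nabla u_i\rangle\to\pm1$, a contradiction.

The normalization gives $\int\langle\nabla u_i,\nabla v_i\rangle=0$, so (i) applies to $v_i$. Thus $u_i$, $v_i$, $|\nabla u_i|$ and $|\nabla v_i|$ are bounded in $W^{1,2}(B_L)$, and their squares are uniformly integrable. They are also locally bounded, since $|\nabla u_i|^2$ and $|\nabla v_i|^2$ are subharmonic. Any limit has Hessians $0$ and $2g$ and is normalized, so it equals $(\pm y,y^2+s)$. This limit is normalized on every $B_t$, which proves (ii).

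For (iii), subtract from each difference the multiple of $u_i$ that makes its gradient orthogonal to $\nabla u_i$. The coefficients tend to zero by the proof of (ii). Now apply (i) to the remainders divided by $\delta_i$. For the first difference the coefficient is even $O(\delta_i)$, since the Poincar\'e inequality for $|\nabla u_i'|$ gives $\fint_{B_L}|\nabla u_i'|^2=1+O(\delta_i)$.

In (iv), the limit $h$ is locally bounded and harmonic away from the axis, hence smooth. For a cutoff function of the form $\zeta(v_i)$ we have
\[
2\int\zeta(v_i)|\nabla^2h_i|^2=\int|\nabla h_i|^2\,\Delta(\zeta(v_i)).
\]
The integrand on the right is bounded and converges away from the axis. So the left side converges to the corresponding integral for $h$, and no mass concentrates on the axis.

For the converse, let $\zeta$ be a cutoff on $\cC$ that vanishes near the axis and equals one outside a thin tube. Then $\|\nabla\zeta\|_{L^2(B_L)}$ is as small as we like. Transplant $\zeta h$ to a smooth domain between $B_{L/2}$ and $B_{3L/4}$ in $M_i$, and let $h_i$ be harmonic with the same boundary values. Then $e=h_i-\zeta h$ is bounded, and
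\[
\int|\nabla e|^2=-\int h\langle\nabla\zeta,\nabla e\rangle+\int e\langle\nabla\zeta,\nabla h\rangle+\int\zeta e\,\Delta h .
\]
The last term tends to zero by (F1). If the tube shrinks slowly as $i\to\infty$, it follows that $h_i\to h$.
\end{proof}

From now on, a function of $(y,s)\in\R^2$ is regarded as a function on the domain of a pair by substituting $(y,s)=(u,w)$. Put
\[
\Delta_0=\partial_y^2+4s\partial_s^2+2m\partial_s,\qquad \cL=\Delta_0-4\partial_s .
\]
Thus $\Delta_0$ is the Laplacian of $\cC$, and $\cL$ is the same operator in two dimensions fewer. The point of the next identity is that it has no term linear in $\varphi$.

\begin{lemma}\label{lem_identity}
Let $(u,v)$ be a pair. Let $Z_1,Z_2$ be smooth functions of $(y,s)$ whose supports have compact preimage $K$ in the domain of the pair. Set
\[
q=\partial_yZ_1+4s\partial_sZ_2+2(m-2)Z_2,\qquad T'=T-2uS .
\]
Then
\begin{multline}\label{eq_identity}
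\int\cL q+2\int\Big[(\partial_yZ_1-2Z_2)|S|^2+(\partial_sZ_1+\partial_yZ_2)\langle S,T'\rangle+(\partial_sZ_2)|T'|^2\Big]\\
=O\Big(\int_K|\varphi|^2\Big).
\end{multline}
The implied constant depends only on $Z_1,Z_2$ and on a bound for $u,v$ on $K$.
\end{lemma}

\begin{proof}
We compute in the variables $(u,v)=(y,y^2+s)$. There $\partial_u=\partial_y-2y\partial_s$, $\partial_v=\partial_s$, and
\[
\cL=\partial_u^2+4u\partial_u\partial_v+4v\partial_v^2+2(n-2)\partial_v,\qquad \partial_u\cL=\Delta_0\partial_u,\qquad\partial_v\cL=\Delta_0\partial_v .
\]
Let $\Psi_1=Z_1-2uZ_2$ and $\Psi_2=Z_2$, and put
\[
a_0=\partial_u\Psi_1,\qquad a_1=\partial_v\Psi_1+\partial_u\Psi_2,\qquad a_2=\partial_v\Psi_2 .
\]
Then $q=a_0+2ua_1+4va_2+2(n-2)\Psi_2$, and the square bracket in \eqref{eq_identity} equals $a_0|S|^2+a_1\langle S,T\rangle+a_2|T|^2$. The vector field $Y=(\cL\Psi_1)\nabla u+(\cL\Psi_2)\nabla v$ satisfies
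\begin{equation}\label{eq_div}
\Div Y=\Delta_0a_0+2u\Delta_0a_1+4v\Delta_0a_2+2n\cL\Psi_2+\sum_j\varphi_j\Delta_0a_j .
\end{equation}
We have the product rules
\begin{align*}
\cL(ua)&=u\cL a+2\partial_ua+4u\partial_va,\\
\cL(va)&=v\cL a+4u\partial_ua+8v\partial_va+2(n-2)a .
\end{align*}
They show that the sum of the first four terms in \eqref{eq_div}, minus $\cL q$, equals
\[
4(\partial_va_0-\partial_ua_1)-16u\partial_ua_2-16v\partial_va_2-8(n-2)a_2+4\cL\Psi_2 .
\]
This vanishes, because $\partial_va_0-\partial_ua_1=-\partial_u^2\Psi_2$. By the chain rule, $\Delta a_j=\Delta_0a_j+O(|\varphi|)$. Hence
\[
\Div Y=\cL q+\sum_j\varphi_j\Delta a_j+O(|\varphi|^2).
\]
Integrating by parts and using \eqref{eq_bochner} gives \eqref{eq_identity}.
\end{proof}

Away from the axis, the integral of $\cL q$ can be computed outright.

\begin{lemma}\label{lem_bulk}
Suppose $M_i\to\cC$, and let $(u_i,v_i)$ be pairs on $B_L$ that converge uniformly to $(y,y^2+s)$. Suppose that $S$, $T$, $\varphi$ and each of their derivatives are $O(\delta_i)$ on compact sets away from the axis, where $\delta_i\to0$. Then $\Rm=O(\delta_i)$ on such sets. Moreover, for every smooth $q$ with compact support in $\{s>0,\ y^2+s<L^2\}$,
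\[
\int_{M_i}\cL q=\int_\cC\cL q+O(\delta_i^2).
\]
\end{lemma}

\begin{proof}
We drop the index $i$ and put $d=m-1$. Set
\[
\psi=\langle\nabla u,\nabla w\rangle=\varphi_1-2u\varphi_0,\qquad\chi=|\nabla w|^2-4w=\varphi_2-4u\varphi_1+4u^2\varphi_0,
\]
and note that $\Delta w=2m-2\varphi_0$.

The level sets $\Sigma=\{u=y,\ w=s\}$ converge smoothly to $S^d/\Gamma$ with radius $\sqrt s$. Let $\gamma$ be the induced metric. The second fundamental form of $\Sigma$ is $-\gamma\otimes\nabla w/(2s)+O(\delta)$. By the Ricci identity, the curvature components with one entry $\nabla u$ or $\nabla v$ are antisymmetrized derivatives of $S$ or $T$, so they are $O(\delta)$. Since $\Ric=0$, the Gauss equation gives $\Ric_\Sigma=(d-1)\gamma/s+O(\delta)$. By (F4), $\gamma$ is $O(\delta)$-close to the round metric. Using the Gauss equation again, we get $\Rm=O(\delta)$.

Write $|\Sigma|=|S^d/\Gamma|\,s^{d/2}e^{\sigma}$. Then $\sigma=O(\delta)$, and the same holds for its derivatives by the first variation of area. The round metric is a critical point of the normalized total scalar curvature, so
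\begin{equation}\label{eq_EH}
\fint_\Sigma R_\Sigma=\frac{d(d-1)}{s}-\frac{2(d-1)}{s}\,\sigma+O(\delta^2).
\end{equation}

In the rest of the proof, $\varphi_j,\psi,\chi$ denote averages over $\Sigma$, so they are functions of $(y,s)$. The symbol $\equiv$ means equality up to $O(\delta^2)$ after pairing with any fixed test function $a(y,s)$. By the coarea formula, the pushforward of the volume measure under $(u,w)$ is $1+\varrho$ times that of $\cC$, where
\begin{equation}\label{eq_density}
\varrho\equiv\sigma-\frac{\varphi_0}{2}-\frac{\chi}{8s}.
\end{equation}
The pushforward for $\cC$ is a multiple of $s^{m/2-1}dy\,ds$. Testing \eqref{eq_bochner} with $a$ gives $\Delta_0\varphi_j\equiv0$, and therefore
\begin{equation}\label{eq_lin1}
\Delta_0\varphi_0\equiv0,\qquad\Delta_0\chi\equiv-8\partial_y\psi-8\varphi_0 .
\end{equation}
The identity $\int\Div(a\nabla w)=0$ gives
\begin{equation}\label{eq_lin2}
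\partial_y\psi+\partial_s\chi+\frac{m-2}{2s}\chi+4s\partial_s\varrho+2\varphi_0\equiv0 .
\end{equation}

For a third relation we use Walczak's formula \cite{Wal}. For complementary orthogonal distributions with second fundamental forms $h_1,h_2$, mean curvature vectors $H_1,H_2$ and integrability tensors $I_1,I_2$, it states that
\[
\Div(H_1+H_2)=K_{\mathrm{mix}}+\sum_{k=1,2}\left(|h_k|^2-|H_k|^2-|I_k|^2\right),
\]
where $K_{\mathrm{mix}}$ is the sum of the mixed sectional curvatures. We apply it to $T\Sigma$ and the span of $\nabla u,\nabla v$. The tensors $h_2,H_2,I_2$ are linear in $S$ and $T$, hence $O(\delta)$. The Gauss equation and $\Ric=0$ give $R_\Sigma=-K_{\mathrm{mix}}+|H_1|^2-|h_1|^2$. Thus
\[
R_\Sigma=-\Div(H_1+H_2)+O(\delta^2).
\]
The field $H_2$ is orthogonal to $\nabla a$. The field $H_1+\nabla\log|\Sigma|$ is $O(\delta)$. By the first variation of area, its inner products with the normal lifts of $\partial_y$ and $\partial_s$ have mean zero on each $\Sigma$. The coefficients of $\nabla a$ with respect to these lifts are constant on $\Sigma$ up to $O(\delta)$, and so is the coarea factor. It follows that
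\[
\int aR_\Sigma=\int\langle\nabla a,H_1\rangle+O(\delta^2)=\int a\,\Delta\log|\Sigma|+O(\delta^2).
\]
Expanding $\Delta(\frac d2\log w+\sigma)$ and comparing with \eqref{eq_EH}, we obtain
\begin{equation}\label{eq_lin3}
\Delta_0\sigma\equiv\frac{m-1}{s}\varphi_0+\frac{m-1}{2s^2}\chi-\frac{2(m-2)}{s}\sigma .
\end{equation}

Now \eqref{eq_density} and \eqref{eq_lin1} give
\[
\Delta_0\varrho\equiv\Delta_0\sigma+\frac{\partial_y\psi+\partial_s\chi+\varphi_0}{s}+\frac{m-4}{4s^2}\chi .
\]
Inserting first \eqref{eq_lin2} and then \eqref{eq_lin3}, we find
\[
\Delta_0\varrho+4\partial_s\varrho\equiv\Delta_0\sigma-\frac{\varphi_0}{s}-\frac{m}{4s^2}\chi\equiv-\frac{2(m-2)}{s}\varrho .
\]
The adjoint of $\cL$ with respect to $s^{m/2-1}dy\,ds$ is $\Delta_0+4\partial_s+2(m-2)/s$. Hence $\int_\cC\varrho\,\cL q=O(\delta^2)$, as claimed.
\end{proof}

\section{The proofs}

Set $P(r)=r^mN(r)$. The exponent in Theorem \ref{thm_main} corresponds to quadratic growth of $P$. For $0<a\leq b\leq m+1$, let $W(t)=\max(t^a,t^b)$. We call a sequence $r_i\to\infty$ an \emph{$(a,b)$-peak} if $M_i\to\cC$, if $P(r_i)>0$, and if for every $t>0$ we have
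\begin{equation}\label{eq_peak}
P(tr_i)\leq2W(t)P(r_i)
\end{equation}
for all large $i$. The weight $W$ is submultiplicative. So if $r_i$ maximizes $P(r)/W(r/\rho_i)$ up to a factor $2$ on some interval, for some $\rho_i>0$, then \eqref{eq_peak} holds whenever $tr_i$ lies in that interval.

The theorem will follow from two propositions. The first describes the blowdown along a peak, and the second shows that only the exponent $2$ is compatible with it.

\begin{prop}\label{prop_limit}
Let $r_i$ be an $(a,b)$-peak, and put $N_i=N(r_i)$. Along a subsequence, there is a nonzero positive semidefinite matrix $\left(\begin{smallmatrix}E&F\\F&G\end{smallmatrix}\right)$ of Radon measures on the axis with the following properties.
\begin{enumerate}
\item[(i)] $(t^2E+G)((-t,t))\leq CtW(t)$ for all $t>0$.
\item[(ii)] For every $L$ there are pairs on $B_L\subset M_i$ that converge uniformly to $(y,y^2+s)$ and satisfy
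\[
N_i^{-1}\left(|S_i|^2,\langle S_i,T_i\rangle,|T_i|^2\right)dV\rightharpoonup(E,F,G),\qquad\int_{B_L}|\varphi|^2=o(N_i).
\]
\item[(iii)] Let $f=F-2yE$ and $\beta=G-4yF+4y^2E$. Then $\beta$ is a locally Lipschitz function with $\beta(0)=0$, and there is a constant $c$ such that
\begin{equation}\label{eq_system}
\beta'=-2mf,\qquad\beta''=4m(m-1)E-c .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By (F2), $N_i\to0$. For each $L\in2^{\mathbb Z}$ and all large $i$, inequality \eqref{eq_peak} provides a normalized pair on $B_L$ with energy at most $3N_iL^{-m}W(L)$. We choose signs as in Lemma \ref{lem_compact}(ii) and pass to a diagonal subsequence. Then the measures in (ii) converge weakly on each $B_L$, and we let $(E,F,G)$ be the part of the limit carried by the axis.

By Lemma \ref{lem_compact}(iv), this part does not change if we add to $u_i$ or $v_i$ a locally bounded harmonic function times $\sqrt{N_i}$. Nor does it change if we add a constant or $o(1)u_i$. So by Lemma \ref{lem_compact}(iii) it is independent of $L$. The energy bound gives (i).

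Away from the axis, elliptic estimates show that $S_i/\sqrt{N_i}$ and $T_i/\sqrt{N_i}$ subconverge smoothly to trace-free tensors $\hat S^L$ and $\hat T^L$. Their Euclidean components are harmonic and square integrable on $B_L$. They extend harmonically across the axis. Indeed, since $m\geq4$, the standard cutoffs of shrinking tubes around the axis have first and second derivatives bounded in $L^2$, while the $L^2$ norms of $\hat S^L$ and $\hat T^L$ on these tubes tend to zero.

By Lemma \ref{lem_compact}(iii), changing $L$ changes $\hat S^L$ and $\hat T^L$ by Hessians. Hence the tensors
\[
\partial_j\hat S^L_{kl}-\partial_k\hat S^L_{jl},\qquad\partial_j\hat T^L_{kl}-\partial_k\hat T^L_{jl}
\]
do not depend on $L$. For $L\geq1$, interior estimates bound them on $B_{L/2}$ by $CL^{-1}(L^{-m}W(L))^{1/2}\leq CL^{-1/2}$. So they vanish. Therefore $\hat S^L$ and $\hat T^L$ are Hessians of harmonic functions, which we may take to be $\Gamma$-invariant.

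Now let $L$ be arbitrary, and start from the pairs on a dyadic ball containing $B_{8L}$. Approximate the two harmonic functions just found as in Lemma \ref{lem_compact}(iv), and subtract $\sqrt{N_i}$ times the approximations from $u_i$ and $v_i$. Then normalize on $B_L$. The new pairs are defined on $B_{4L}$ and have the same measures $(E,F,G)$ on the axis. Away from the axis they satisfy $S_i,T_i=o(\sqrt{N_i})$. This proves the first statement in (ii).

Since the energy concentrates on a null set, H\"older's inequality shows that $S_i$ and $T_i$ are $o(\sqrt{N_i})$ in $L^{2n/(n+2)}(B_L)$. By \eqref{eq_grad} and the Sobolev-Poincar\'e inequality, $\int_{B_L}|\varphi|^2=o(N_i)$. For $L=1$ the new pairs have energy at least $N_i$, by the definition of $N$. Hence $(E+G)([-1,1])>0$.

To prove (iii), let $H(y,s)$ be smooth with compact support, and take $L$ large. We apply Lemma \ref{lem_identity} with
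\[
Z_1=4s\partial_sH+2(m-2)H,\qquad Z_2=-\partial_yH,
\]
for which $q=0$. Write $h=H(\cdot,0)$ and $k=\partial_sH(\cdot,0)$. Dividing \eqref{eq_identity} by $N_i$ and passing to the limit, we get
\[
2(m-1)\int h'\,dE+\int(2mk-h'')\,df-\int k'\,d\beta=0 .
\]
The test functions $h$ and $k$ are arbitrary. Hence $\beta'=-2mf$, and $f'+2(m-1)E$ is constant. This is \eqref{eq_system}. As $\beta''$ is a measure, $\beta$ is a locally Lipschitz function. Finally, (i) gives
\begin{equation}\label{eq_betabound}
\int_{-t}^t\beta\leq CtW(t).
\end{equation}
Since $\beta\geq0$ and $a>0$, it follows that $\beta(0)=0$.
\end{proof}

\begin{prop}\label{prop_exponent}
In Proposition \ref{prop_limit} we have $E\neq0$ and $c\neq0$. Consequently, every $(a,b)$-peak satisfies $a\leq2\leq b$.
\end{prop}

\begin{proof}
The matrix $\left(\begin{smallmatrix}E&f\\f&\beta\end{smallmatrix}\right)$ is positive semidefinite and nonzero. If $E=0$, then $f=0$, so $\beta$ is constant and hence zero. Thus $E\neq0$.

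Suppose that $c=0$. Then $\beta\not\equiv0$ by \eqref{eq_system}. On $\{\beta>0\}$ we have $E\geq f^2/\beta$, and so
\[
\beta''\geq\frac{m-1}{m}\,\frac{(\beta')^2}{\beta}.
\]
This says that $\beta^{1/m}$ is convex on each interval where it is positive. Being continuous and nonnegative, it is convex on $\R$. It vanishes at $0$, so almost everywhere
\begin{equation}\label{eq_convex}
y\beta'\geq m\beta .
\end{equation}

Choose $\tau$ such that $\beta$ does not vanish identically on $\{y^2<\tau/2\}$. Let $Q$ be a smooth convex function with $Q'=-1$ on $(-\infty,\tau/2]$ and $Q=0$ on $[\tau,\infty)$. Put $q_1=Q(y^2+s)$. Using the pairs from Proposition \ref{prop_limit}(ii) with $L$ large, define
\[
D_i=\int_{M_i}\cL q_1-\int_\cC\cL q_1 .
\]
We will show that $D_i/N_i$ has a negative limit, and then that $D_i\geq-o(N_i)$.\\

Choose $q_2=\xi(y)\eta(s)$, with $\xi\in C_c^\infty(\R)$ and $\eta\in C_c^\infty((1,2))$, such that
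\[
\int_0^\infty(q_1-q_2)(y,s)\,s^{m/2-2}\,ds=0\qquad\text{for all }y.
\]
Let $Z_1=0$ and
\[
Z_2(y,s)=\frac14\int_0^1(q_1-q_2)(y,\lambda s)\,\lambda^{m/2-2}\,d\lambda .
\]
Then $Z_2$ is smooth, and its support meets $\{s\geq-1\}$ in a compact set. It satisfies $4s\partial_sZ_2+2(m-2)Z_2=q_1-q_2$. On the axis,
\[
Z_2=\frac{Q(y^2)}{2(m-2)},\qquad\partial_yZ_2=\frac{yQ'(y^2)}{m-2},\qquad\partial_sZ_2=\frac{Q'(y^2)}{2m}.
\]
Lemma \ref{lem_identity}, applied on $\R^n$, gives $\int_\cC\cL(q_1-q_2)=0$. By elliptic estimates and \eqref{eq_grad}, Lemma \ref{lem_bulk} applies to $q_2$ with some $\delta_i=o(\sqrt{N_i})$. Hence $D_i=\int_{M_i}\cL(q_1-q_2)+o(N_i)$. Now Lemma \ref{lem_identity} on $M_i$ yields
\[
\lim_{i\to\infty}\frac{D_i}{N_i}=\frac{2}{m-2}\int Q(y^2)\,dE-\frac{2}{m-2}\int yQ'(y^2)f\,dy-\frac1m\int Q'(y^2)\beta\,dy .
\]
Substitute $E=\beta''/(4m(m-1))$ and $f=-\beta'/(2m)$, and integrate the first term by parts. By \eqref{eq_convex},
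\begin{equation}\label{eq_negative}
\begin{aligned}
\lim_{i\to\infty}\frac{D_i}{N_i}&=\frac1m\int|Q'(y^2)|\Big(\beta-\frac{y\beta'}{m-1}\Big)dy\\
&\leq-\frac{1}{m(m-1)}\int|Q'(y^2)|\,\beta\,dy<0 .
\end{aligned}
\end{equation}

For the lower bound, let $V(t)=|\{v_i<t\}|$ and $V_0(t)=\omega_nt^{n/2}/|\Gamma|$. Since $\cL q_1=4vQ''(v)+2(n-2)Q'(v)$, we have
\begin{equation}\label{eq_D}
D_i=\int_{\tau/2}^\tau Q''(t)\Big(4t\,dV(t)-2(n-2)V(t)\,dt-4V_0(t)\,dt\Big).
\end{equation}
By the divergence theorem, the measure $4t\,dV(t)-2nV(t)\,dt$ is the pushforward under $v_i$ of $-\varphi_2$ times the volume measure. Its total variation is $o(\sqrt{N_i})$. So there are constants $\lambda_i$ with $V=\lambda_iV_0+o(\sqrt{N_i})$ on $[\tau/2,\tau]$, and
\[
D_i=4(\lambda_i-1)\int Q''V_0\,dt+o(\sqrt{N_i}).
\]
We already know that $D_i=O(N_i)$. Therefore
\begin{equation}\label{eq_Vclose}
V-V_0=o(\sqrt{N_i})\qquad\text{uniformly on }[\tau/2,\tau].
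\end{equation}
For almost every $t$, the Cauchy-Schwarz inequality and the coarea formula give
\[
|\{v_i=t\}|^2\leq\int_{\{v_i=t\}}|\nabla v_i|\int_{\{v_i=t\}}|\nabla v_i|^{-1}\leq2nV(t)V'(t).
\]
Together with (F3), this shows that
\[
4tV'-2(n-2)V\geq2nV_0^{2/n}V^{1-2/n}-2(n-2)V\geq4V_0-C(V-V_0)^2 .
\]
The last step uses that the middle expression, as a function of $V$, has value $4V_0$ and derivative zero at $V=V_0$. By \eqref{eq_D} and \eqref{eq_Vclose} we get $D_i\geq-o(N_i)$, which contradicts \eqref{eq_negative}. Hence $c\neq0$.\\

Finally, test the second equation in \eqref{eq_system} with a bump function at scale $t$. By Proposition \ref{prop_limit}(i) and \eqref{eq_betabound}, $|c|\leq Ct^{-2}W(t)$ for all $t>0$. Letting $t\to0$ shows that $a\leq2$. Letting $t\to\infty$ shows that $b\geq2$.
\end{proof}

It remains to produce suitable peaks.

\begin{proof}[Proof of Theorem \ref{thm_main}]
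\emph{Step 1: the cone is unique.} The set of tangent cones at infinity is connected. If it is not $\{\cC\}$, it contains cones $\cC_j\neq\cC$ with $\cC_j\to\cC$. For large $j$, the cone $\cC_j$ does not split. Indeed, suppose $\cC_j=\R\times C(Y_j)$. The axis is the only line through the vertex of $\cC$, so $Y_j\to S^{m-1}/\Gamma$. By \cite{And,Col}, the $Y_j$ are then smooth Einstein manifolds and converge smoothly. So (F4) gives $\cC_j=\cC$.

Fix a large $j$, and let $\rho_k\to\infty$ be scales that produce $\cC_j$. By (F2), $\liminf N(\rho_k)>0$. Take $(a,b)=(m-1,m+1)$, and let $r_k\geq1$ maximize
\[
\frac{P(r)}{W(r/\rho_k)}=\rho_k^m\,N(r)\min(r/\rho_k,\rho_k/r)
\]
up to a factor $2$. As $N\leq1$, the ratio $r_k/\rho_k$ stays in a compact subset of $(0,\infty)$. So the scales $r_k$ also produce $\cC_j$. A diagonal sequence in $j$ is an $(m-1,m+1)$-peak. Since $m-1>2$, this contradicts Proposition \ref{prop_exponent}. From now on, $M_i\to\cC$ for every sequence $r_i\to\infty$.\\

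\emph{Step 2: the upper bound for $N$.} Let $2<a<m$, and suppose that $P(\rho_i)\rho_i^{-a}\to\infty$ for some $\rho_i\geq1$. Take $b=m+1$, and let $r_i\geq1$ maximize $P(r)/W(r/\rho_i)$ up to a factor $2$. Then $P(r_i)r_i^{-a}\geq\frac12P(\rho_i)\rho_i^{-a}$, so $r_i\to\infty$. This is a peak with $a>2$, which is impossible. Hence, for every $\eta\in(0,1)$ and all $r\geq1$,
\begin{equation}\label{eq_upper}
N(r)\leq C_\eta\, r^{2-m+\eta}.
\end{equation}

\emph{Step 3: the harmonic function.} For large $r$, choose a normalized pair $(u_r,v_r)$ on $B_r$ with energy at most $N(r)+r^{-n}$. Applying Lemma \ref{lem_bulk} to these pairs, on slightly smaller balls, gives the curvature bound stated in the introduction. By Lemma \ref{lem_compact}(iii), \eqref{eq_upper} and the mean value inequality, for a suitable sign we have
\[
\sup_{B_{r/2}}|\nabla u_{r'}\mp\nabla u_r|\leq C_\eta\, r^{(2-m+\eta)/2}\qquad\text{for }r\leq r'\leq2r .
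\]
The right side is summable over dyadic scales. After fixing signs, we obtain a harmonic function $u$ on $M$ with
\begin{equation}\label{eq_global}
\sup_{B_{r/2}}|\nabla u-\nabla u_r|\leq C_\eta\, r^{(2-m+\eta)/2}.
\end{equation}
Thus $\nabla u$ is bounded and $\fint_{B_r}|\nabla u|^2\to1$. Integrating the Bochner formula for $u-u_r$ against a cutoff function, and using \eqref{eq_upper} and \eqref{eq_global}, we get
\begin{equation}\label{eq_hessupper}
\int_{B_{r/4}}|\nabla^2u|^2\leq C_\eta\, r^{1+\eta}.
\end{equation}

If $\nabla^2u\equiv0$, then (a) holds. Assume from now on that $\nabla^2u\not\equiv0$. We have $\int_{B_r}|\nabla^2u_r|^2\leq C(P(r)/r+r^{-2})$, and $\nabla^2u_r\to\nabla^2u$ locally by \eqref{eq_global}. So there is $c_0>0$ with
\begin{equation}\label{eq_linear}
P(r)\geq c_0r\qquad\text{for all large }r .
\end{equation}

\emph{Step 4: the lower bound for $N$.} Suppose that $P(R_i)\leq R_i^{2-2\eta}$ for some $\eta\in(0,1)$ and some $R_i\to\infty$. Take $(a,b)=(\frac12,2-\eta)$ and $\rho_i=R_i^{\eta/2}$. Let $r_i$ maximize $P(r)/W(r/\rho_i)$ on $[1,R_i]$ up to a factor $2$. By \eqref{eq_linear}, the value at $r_i$ is at least $c_0\rho_i/2$.

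For bounded $r$, the value is $O(\rho_i^{1/2})$. Hence $r_i\to\infty$. For fixed $L$ and $r\in[R_i/L,R_i]$, restricting pairs and using Lemma \ref{lem_compact}(ii) gives $P(r)\leq C_LP(R_i)$. So the value at such $r$ is at most $C_LR_i^{-\eta}\rho_i^2=C_L$. Hence $r_i/R_i\to0$. Thus $r_i$ is a peak with $b<2$, which is impossible. Together with \eqref{eq_upper}, this proves
\begin{equation}\label{eq_P}
P(r)=r^{2+o(1)},\qquad\text{that is,}\qquad N(r)=r^{3-n+o(1)}.
\end{equation}

\emph{Step 5: the lower bound for the Hessian.} Let $\rho_i\to\infty$ be arbitrary. Take $(a,b)=(1,3)$, and let $r_i\geq1$ maximize $P(r)/W(r/\rho_i)$ up to a factor $2$. Then $P(r_i)\geq\frac12W(r_i/\rho_i)P(\rho_i)$, and \eqref{eq_P} forces $r_i=\rho_i^{1+o(1)}$. So $r_i$ is a peak. Along a subsequence, Proposition \ref{prop_exponent} gives $L$ with $E((-L,L))>0$.

Let $(u_i,v_i)$ be the normalized pairs on $B_L$ constructed for Proposition \ref{prop_limit}(ii), and view $\tilde u_i=u/r_i$ as a function on $M_i$. We claim that
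\[
\liminf_{i\to\infty}N_i^{-1}\int_{B_L}|\nabla^2\tilde u_i|^2>0 .
\]
We may assume that this quantity stays bounded. By Lemma \ref{lem_compact}(i), we can then write $\tilde u_i=\kappa_iu_i+\sqrt{N_i}\,h_i$, where $h_i$ is harmonic with bounded Dirichlet integral. Here $\kappa_i^2\to1$, because $\fint|\nabla\tilde u_i|^2\to1$. By Lemma \ref{lem_compact}(iv), the limit of $N_i^{-1}|\nabla^2\tilde u_i|^2dV$ restricts to $E$ on the axis. This proves the claim.

Scaling back, we obtain $\int_{B_{Lr_i}}|\nabla^2u|^2\geq c_1P(r_i)/r_i=\rho_i^{1+o(1)}$ for some $c_1>0$. Since the sequence $\rho_i$ was arbitrary, for each $\eta>0$ and all large $\rho$ we have
\[
\int_{B_{\rho^{1+\eta}}}|\nabla^2u|^2\geq\rho^{1-\eta}.
\]
With \eqref{eq_hessupper} and \eqref{eq_P}, this gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_five}]
We may assume that $M$ is not $\R^5$. By the codimension four theorem of Cheeger-Naber \cite{CN}, a tangent cone that splits is $\R\times C(Y)$ with $Y$ a smooth Einstein three-manifold. Hence it is $\R\times\R^4/\Gamma$, where $\Gamma$ is nontrivial and acts freely on $S^3$. So Theorem \ref{thm_main} applies and provides a nonconstant harmonic function of linear growth.

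By Cheeger-Colding-Minicozzi \cite{CCM}, if the harmonic functions of linear growth form a space of dimension $k+1$, then every tangent cone at infinity splits off $\R^k$. This gives the converse. It also shows that every nonconstant harmonic function of linear growth agrees with the function in Theorem \ref{thm_main}, up to a factor and an additive constant.
\end{proof}

\end{document}
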